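\documentclass{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\begin{document}

\title{Absolutely simple abelian varieties over $\FF_q$ with prescribed Newton polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over all but finitely many finite fields, every symmetric Newton polygon which is not supersingular occurs for an absolutely simple, principally polarized abelian variety. This answers a question of Howe--Zhu for these fields, and shows that the field of definition in the theorem of Lenstra--Oort can be chosen independently of the polygon. Over the prime field $\FF_p$ with $p \geq 7$, we obtain the same conclusion in all dimensions above an absolute constant. The main step is an inequality for discriminants which forces most members of a short family of sparse Weil polynomials to be irreducible.
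\end{abstract}

\maketitle

\section{Introduction}

Which Newton polygons belong to absolutely simple abelian varieties over a given finite field $\FF_q$? Write $q = p^a$. The Newton polygon of a $g$-dimensional abelian variety over $\FF_q$ records the $p$-adic valuations of its Frobenius eigenvalues, or equivalently its formal isogeny type. It is a \emph{symmetric Newton polygon of dimension $g$}: a convex piecewise linear function $\xi$ on $[0,2g]$ with $\xi(0)=0$, vertices in $\ZZ^2$, and slopes in $[0,1]$, in which the slopes $\lambda$ and $1-\lambda$ have the same multiplicity. We call $\xi$ \emph{supersingular} if its only slope is $1/2$.

Manin \cite{manin} conjectured that every symmetric Newton polygon comes from an abelian variety in characteristic $p$. This was proved by Honda and Serre (see \cite{tate}), using products with one factor for each simple constituent of the polygon and its dual. Lenstra--Oort \cite{lenstra-oort} then showed that over $\overline{\FF}_p$ the abelian variety can be taken to be simple, provided that $\xi$ is not supersingular. The proviso is needed, as a supersingular abelian variety is geometrically isogenous to a power of an elliptic curve.

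Howe--Zhu \cite[\S 1]{howe-zhu} asked the same question over a \emph{given} finite field, and answered it affirmatively for ordinary polygons. For fixed $q$ and large $g$, van Bommel--Costa--Li--Poonen--Smith \cite[\S 1.1]{vanbommel-etc} constructed absolutely simple, principally polarized abelian varieties of any prescribed $p$-rank; this controls the multiplicity of the slope $0$ but not the other slopes. In another direction, Chai--Oort \cite{chai-oort} proved that the nonsupersingular Newton strata in the moduli space of principally polarized abelian varieties are geometrically irreducible and have large monodromy. By the method of Chavdarov \cite{chavdarov}, this yields absolutely simple points over $\FF_q$ once $q$ is large in terms of both $p$ and $\xi$. To our knowledge, the question of Howe--Zhu has not been answered for any single finite field. We answer it for all but finitely many.

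\begin{theorem} \label{thm:large}
There is an absolute constant $q_0$ with the following property. For every prime power $q \geq q_0$, every symmetric Newton polygon (of any dimension) which is not supersingular is the Newton polygon of an absolutely simple, principally polarized abelian variety over $\FF_q$.
\end{theorem}

In large dimension, we can also treat nearly all of the remaining fields.

\begin{theorem} \label{thm:prime}
There is an absolute constant $g_0$ with the following property. For every prime $p \geq 7$, every symmetric Newton polygon of dimension $g \geq g_0$ which is not supersingular is the Newton polygon of an absolutely simple, principally polarized abelian variety over $\FF_p$.
\end{theorem}

Since the conclusion persists under base extension, it fails for at most finitely many pairs $(q,\xi)$ with $\xi$ not supersingular, in all characteristics $p \geq 7$ taken together.

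By the Honda--Tate theorem, the task is to write down suitable irreducible Weil polynomials. Its difficulty is governed by the \emph{depth} $D = g/2 - \xi(g)$, which measures the distance from $\xi$ to the supersingular polygon. When $D$ is large, there is room to impose congruences on most coefficients, and we follow the approach of \cite{howe-zhu} and \cite[\S 5]{vanbommel-etc} (Lemma~\ref{lem:large depth}). When $D$ is small, the divisibility conditions imposed by $\xi$ nearly exhaust the Weil bounds. The polynomials available to us then have only $O(q^D)$ terms, however large $g$ may be, so we cannot prescribe their reductions at an auxiliary prime.

We instead vary the position of a single term. This moves the roots very little $p$-adically, while in $\CC$ they stay on a fixed circle. If many members of the resulting family were reducible, then many of them would have factors of at most half the degree passing through the same small $p$-adic discs. The discriminant of the product of these factors would then violate the product formula (Lemma~\ref{lem:inequality}). The same inequality, applied over cyclotomic fields, gives absolute simplicity (Lemma~\ref{lem:small depth}).

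This argument has several antecedents. Discriminant estimates of this kind go back to Fekete \cite{fekete} and underlie the equidistribution of points of small height \cite{bilu, favre-rivera}. The principle that a rational factor must take its proportional share of the roots in a $p$-adic disc is the basis of Sprind\v{z}uk's approach to Hilbert irreducibility (see \cite{bombieri}). Sequences of Weil polynomials with few common roots, whose factors are controlled through Newton polygons, were used by Kedlaya \cite{kedlaya} to produce simple abelian varieties of prescribed order over $\FF_2$. What we need in addition is an estimate which is uniform in the degree.

We close the introduction with some remarks on the scope of the results.
\begin{itemize}
\item
The constants $q_0$ and $g_0$ are effective, but we have not computed them. The question of Howe--Zhu remains open for the finitely many fields with $q < q_0$, and we do not know whether any exception actually occurs.
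\item
The proof of Theorem~\ref{thm:prime} uses the inequality $(\sqrt{p}-1)^{-1} + p^{-1/2} < 1$, which fails for $p \leq 5$. Over $\FF_2$, $\FF_3$, and $\FF_5$ we therefore leave infinitely many polygons untreated.
\item
Except when $D = 1/2$, the abelian varieties we construct have as their geometric endomorphism algebra a CM field of degree $2g$; see the proof of Lemma~\ref{lem:criterion}.
\end{itemize}

\section{Setup}

Throughout, fix embeddings of $\overline{\QQ}$ into $\CC$ and $\Qpbar$, and let $v$ be the valuation on $\Qpbar$ with $v(q)=1$. Let $\xi$ be a symmetric Newton polygon of dimension $g$ which is not supersingular, and let $2s$ be the multiplicity of its slope $1/2$. We say that $\xi$ is \emph{realized over $\FF_q$} if it is the Newton polygon of an absolutely simple, principally polarized abelian variety over $\FF_q$.

Put $\delta(k) = k/2 - \xi(k)$, so that the depth is $D = \delta(g)$. The function $\delta$ is concave, strictly increasing on $[0,g-s]$, and constant on $[g-s,g]$. At a lattice point $(k,\xi(k))$, the number $2\delta(k)$ is an integer congruent to $k$ modulo $2$. In particular, $2D$ is a positive integer congruent to $g-s$ modulo $2$, and
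\begin{equation} \label{eq:concavity}
\delta(k) \geq Dk/g \qquad (0 \leq k \leq g).
\end{equation}

By a \emph{$q$-symmetric polynomial} we mean
\[
f(x) = \sum_{k=0}^{2g} c_k x^{2g-k} \in \ZZ[x] \qquad \text{with} \qquad c_0 = 1, \quad c_{2g-k} = q^{g-k} c_k \quad (0 \leq k \leq g).
\]
It is determined by $c_1,\dots,c_g$, and has the form $x^g h(x+q/x)$ for a monic $h \in \ZZ[t]$ of degree $g$. Its Newton polygon equals $\xi$ if and only if $v(c_k) \geq \xi(k)$ for $1 \leq k \leq g$, with equality at the vertices. Put $T_m(z) = z^m + z^{-m}$ and define
\begin{align*}
F(z) &= q^{-g} z^{-g} f(\sqrt{q}\, z) = T_g(z) + \sum_{k=1}^{g-1} c_k q^{-k/2} T_{g-k}(z) + c_g q^{-g/2}, \\
w(f) &= \sum_{k=1}^g |c_k| q^{-k/2}, \\
N(f) &= (-q)^g F(1) F(-1) = \prod_{h(t)=0} (4q - t^2) \in \ZZ.
\end{align*}
We call $F$ the \emph{normalization} of $f$ and $w(f)$ its \emph{weight}. For $0 \leq m < g$ with $g+m$ odd, put
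\[
\phi_m(x) = q^{(g-m-1)/2} \left( x^{g+m} + q^m x^{g-m} \right) \in \ZZ[x].
\]
Adding $\phi_m$ to $f$ has the effect of adding $q^{-1/2} T_m$ to $F$.

We locate the complex roots using a criterion of DiPippo--Howe \cite[Lemma~3.3.1]{dipippo-howe}.

\begin{lemma} \label{lem:roots}
If $w(f) < 1$, then $f$ has $2g$ distinct roots on the circle $|x| = \sqrt{q}$, none of them real.
\end{lemma}
\begin{proof}
On the unit circle, $F$ is real and
\begin{equation} \label{eq:close to Tg}
|F(z) - T_g(z)| \leq 2w(f).
\end{equation}
Hence $F$ takes alternating signs at consecutive $2g$-th roots of unity.
\end{proof}

We say that a $q$-symmetric polynomial $f$ is \emph{admissible} if $w(f) < 1$, its Newton polygon is $\xi$, and
\begin{equation} \label{eq:honda-tate}
[\QQ_p(\pi):\QQ_p]\, v(\pi) \in \ZZ \qquad \text{for every root $\pi$ of $f$.}
\end{equation}
Condition \eqref{eq:honda-tate} is automatic when $a=1$. By the Honda--Tate theorem \cite{tate}, an irreducible admissible polynomial is the characteristic polynomial of Frobenius of a simple $g$-dimensional abelian variety over $\FF_q$. For such a polynomial, let $\pi$ be a root, let $K = \QQ(\pi)$ be the associated CM field, and let $K^+ = \QQ(\pi + q/\pi)$ be its maximal real subfield.

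\begin{lemma} \label{lem:nonsquare}
Let $f$ be admissible and irreducible. If $N(f)$ is not a square, then $K/K^+$ is ramified at a finite prime and $\sqrt{-1} \notin K$.
\end{lemma}
\begin{proof}
For $t = \pi + q/\pi$, we have $K = K^+(\sqrt{t^2-4q})$ and $N(f) = \Norm_{K^+/\QQ}(4q-t^2)$. Thus $4q-t^2$ has odd valuation at some prime of $K^+$, which must ramify in $K$. If $\sqrt{-1}$ were in $K$, then $4q-t^2$ would be a square in $K^+$.
\end{proof}

For polarizations, we use two results of Howe \cite[Theorems~1.1 and~1.2]{howe}: a simple abelian variety over a finite field is isogenous to a principally polarized one if its dimension is odd, or if $K$ is a CM field and $K/K^+$ is ramified at a finite prime. The test for absolute simplicity in the next lemma is a variant of \cite[Proposition~3]{howe-zhu}.

\begin{lemma} \label{lem:criterion}
Let $f$ be admissible and irreducible, and suppose that both of the following hold.
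\begin{enumerate}
\item[(a)] Either $g$ is odd or $N(f)$ is not a square.
\item[(b)] Either $D = 1/2$, or else the only roots of unity in $K$ are $\pm 1$ and $f \notin \ZZ[x^d]$ for all $d>1$.
\end{enumerate}
Then $\xi$ is realized over $\FF_q$.
\end{lemma}
\begin{proof}
By (a), Lemma~\ref{lem:nonsquare}, and Howe's theorems, the isogeny class attached to $f$ contains a principally polarized abelian variety $A$. It remains to check that $A$ is absolutely simple.

Over each finite extension of $\FF_q$, the characteristic polynomial of Frobenius of $A$ is a power of an irreducible polynomial. Hence $A$ is geometrically isogenous to $B^j$ for some simple $B$. The depth of $\xi$ is $j$ times the depth of the polygon of $B$, and the latter lies in $\frac12 \ZZ$. If $D = 1/2$, this forces $j=1$.

In the other case of (b), fix $n \geq 1$ and put $K' = \QQ(\pi^n)$ and $d = [K:K']$. Each conjugate of $\pi$ over $K'$ is $\pi$ times a root of unity, so $\Norm_{K/K'}(\pi)/\pi^d$ is a root of unity in $K$. Therefore $\pi^d \in K'$. If $P$ is the minimal polynomial of $\pi^d$, then $P(x^d)$ vanishes at $\pi$ and has degree at most $d[K':\QQ] = 2g$, so it equals $f$. Hence $d=1$. Thus $\QQ(\pi^n) = K$ for all $n$, so $A$ is absolutely simple with geometric endomorphism algebra $K$.
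\end{proof}

For $x \in \Qpbar^\times$, put $\eps(x) = 1/2 - v(x)$. We say that $f$ is \emph{noncyclotomic} if its normalization does not vanish at any root of unity.

\begin{lemma} \label{lem:orbits}
Let $f$ be admissible.
\begin{enumerate}
\item[(a)] The roots $\beta$ of $f$ with $\eps(\beta) > 0$ form at most $2D$ orbits under $\Gal(\Qpbar/\QQ_p)$, and each such orbit $\Omega$ satisfies $\sum_{\beta \in \Omega} \eps(\beta) \geq 1/2$.
\item[(b)] If $f$ is noncyclotomic, then each irreducible factor of $f$ over $\QQ$ has a root $\beta$ with $\eps(\beta) > 0$. If in addition $D=1/2$, then $f$ is irreducible.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:honda-tate}, the sum over an orbit lies in $\frac12\ZZ$. The sum over all roots with $\eps(\beta)>0$ is $D$, so (a) follows. The roots of a factor over $\QQ$ are permuted by $\beta \mapsto \overline{\beta} = q/\beta$, which negates $\eps$. If none has $\eps(\beta)>0$, then all have $\eps(\beta)=0$. In that case $\beta^2/q$ is an algebraic integer with all conjugates on the unit circle, hence a root of unity by Kronecker's theorem. Together with (a), this proves (b).
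\end{proof}

\section{Local factorizations}

We next give a condition which implies \eqref{eq:honda-tate} and is stable under small $p$-adic perturbations. Suppose that $f$ has Newton polygon $\xi$. Consider an edge of slope $\lambda$ over the interval $[k_0, k_0+n]$, and write $a\lambda = b/e$ in lowest terms. Then $e$ divides $n$, and the \emph{residual polynomial} of the edge is
\[
\psi(Y) = \sum_{j=0}^{n/e} \frac{c_{k_0+je}}{q^{\xi(k_0+je)}}\, Y^{n/e-j} \in \FF_p[Y].
\]
For each root $\pi$ of $f$ with $v(\pi) = \lambda$, the residue of $\pi^e/p^b$ is a root of $\psi$.

We say that a $q$-symmetric polynomial with Newton polygon $\xi$ is \emph{regular} if:
\begin{itemize}
\item the residual polynomials of the edges of slope less than $1/2$ are separable, and are irreducible if $a>1$; and
\item if $a$ is even and $s>0$, the residual polynomial of slope $1/2$ has no irreducible factor of odd degree.
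\end{itemize}
A \emph{perturbation} of $f$ is a $q$-symmetric polynomial obtained by adding to each $c_k$ $(1 \leq k \leq g)$ an integer of valuation strictly greater than $\xi(k)$. The \emph{class} of $\gamma \in \Qpbar^\times$ is the disc $\{x : v(x-\gamma) > v(\gamma)\}$. The classes partition $\Qpbar^\times$ and are permuted by $\Gal(\Qpbar/\QQ_p)$.

\begin{lemma} \label{lem:regular}
Let $f$ be regular.
\begin{enumerate}
\item[(a)] Condition \eqref{eq:honda-tate} holds.
\item[(b)] Every perturbation of $f$ is regular, and has the same number of roots as $f$ in each class.
\item[(c)] If $\pi$ is a root of $f$ with $\eps(\pi)>0$, then the wild inertia group of $\QQ_p$ acts transitively on the roots of $f$ in the class of $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), we may assume that $a>1$ and, replacing $\pi$ with $q/\pi$ if needed, that $\lambda = v(\pi) \leq 1/2$. If $\lambda < 1/2$, then $\QQ_p(\pi)$ has ramification index divisible by $e$ and residue degree divisible by $n/e$; this suffices because $n\lambda \in \ZZ$. If $\lambda = 1/2$, then the ramification index is even when $a$ is odd, and the residue degree is even when $a$ is even.

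For (b), note that a perturbation does not change the Newton polygon or the residual polynomials. Given $\gamma \in \Qpbar^\times$, divide the polynomial $f(\gamma y)$ by a coefficient of least valuation and reduce modulo the maximal ideal. The multiplicity of $y=1$ as a root of this reduction is the number of roots of $f$ in the class of $\gamma$. Up to a scalar, the reduction is also unchanged by a perturbation.

For (c), take $\gamma = \pi$. The reduction is then a monomial times $\psi(y_0 y^e)$, where $y_0$ is the residue of $\pi^e/p^b$. As $y_0$ is a simple root of $\psi$, the class of $\pi$ contains exactly $p^\nu$ roots of $f$, where $p^\nu$ is the largest power of $p$ dividing $e$. The wild inertia group preserves this class, because reducing $\sigma(\pi)/\pi$ defines a continuous homomorphism from this pro-$p$ group to $\overline{\FF}_p^\times$. On the other hand, $\pi$ has degree at least $p^\nu$ over the maximal tamely ramified extension of $\QQ_p$, by comparison of value groups. Hence the orbit of $\pi$ consists of all $p^\nu$ roots.
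\end{proof}

\section{A discriminant inequality}

In this section, we bound the number of members of a family $f + u\phi_m$ which can have factors of small degree in the same $p$-adic position. We begin with two estimates for Vandermonde determinants.

\begin{lemma} \label{lem:complex vandermonde}
Let $F$ be the normalization of a $q$-symmetric polynomial and let $0 < r \leq 1$. If $\alpha_1,\dots,\alpha_n$ are points of the unit circle at which $|F| \leq 2r$, then
\[
\prod_{i \neq i'} |\alpha_i - \alpha_{i'}| \leq (4n)^n\, r^{n^2/(2g) - 2n}.
\]
\end{lemma}
\begin{proof}
The product equals $|\det(\alpha_i^j)|^2$, where $j$ runs over the integers with $-n/2 < j \leq n/2$. Let $P_k$ be the monic Chebyshev polynomial of degree $k$ for the interval $[-2r,2r]$, so that $|P_k| \leq 2r^k$ there. For $j \neq 0$, write $j = \pm(k_j g + l)$ with $k_j \geq 0$ and $1 \leq l \leq g$. Then $z^{\pm l} P_{k_j}(F(z))$ equals $z^j$ plus a linear combination of monomials $z^{j'}$ with $|j'| < |j|$. Replacing each $z^j$ by this Laurent polynomial therefore preserves the determinant. By Hadamard's inequality, the product is at most $(4n)^n r^{2\sum k_j}$. To conclude, note that
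\[
\sum_{j \neq 0} k_j \geq \sum_{j \neq 0} \left( \frac{|j|}{g} - 1 \right) = \frac{\lfloor n^2/4 \rfloor}{g} - (n-1) \geq \frac{n^2}{4g} - n. \qedhere
\]
\end{proof}

\begin{lemma} \label{lem:p-adic vandermonde}
Let $P$ be a monic polynomial of degree $d \geq 1$ over the valuation ring of $\Qpbar$ and let $\rho \geq 0$. If $y_1,\dots,y_n$ are elements of this ring with $v(P(y_i)) \geq \rho$, then
\[
\sum_{i \neq i'} v(y_i - y_{i'}) \geq \rho \left( \frac{n^2}{d} - n \right).
\]
\end{lemma}
\begin{proof}
The sum equals $2v(\det(y_i^j))$, where $0 \leq j < n$. Writing $j = kd+l$ with $0 \leq l < d$, we may replace $y^j$ by $y^l P(y)^k$. The sum is thus at least $2\rho \sum_j \lfloor j/d \rfloor$. Since the average of the remainders $l$ is at most $(d-1)/2$, we have $2\sum_j \lfloor j/d \rfloor \geq n(n-d)/d$.
\end{proof}

For the rest of this section and the next, assume that $D \geq 1$, that $f$ is regular, and that $u$ is a nonzero integer with
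\begin{equation} \label{eq:room}
w(f) + |u| q^{-1/2} < 1.
\end{equation}
For $1 \leq m < g/2$ with $g+m$ odd, put
\[
f_m = f + u\phi_m.
\]
By \eqref{eq:concavity} we have $\delta(g-m) > 1/2$, so $f_m$ is a perturbation of $f$. By Lemma~\ref{lem:regular} and \eqref{eq:room}, both $f$ and $f_m$ are regular and admissible.

\begin{lemma} \label{lem:inequality}
Let $M < g/2$, and let $I$ be a set of $R \geq 1$ integers $m \in [1,M]$ for which $g+m$ is odd and $f_m$ is noncyclotomic. Let $K_0$ be a number field. For each $m \in I$, let $B_m \in K_0[x]$ be a monic polynomial of degree at most $g$ whose norm to $\QQ[x]$ divides $f_m$.

Let $\Omega$ be one of the orbits of roots of $f$ described in Lemma~\ref{lem:orbits}(a). Suppose that for each $\beta \in \Omega$ there is an embedding $\iota\colon K_0 \to \overline{\QQ}$ such that for all $m \in I$, every root of $f_m$ in the class of $\beta$ is a root of $\iota(B_m)$. Then
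\begin{equation} \label{eq:main inequality}
\frac{1}{16} \leq \log_q |u| + \frac{2DM}{g} + \frac{4D + 2 + 2\log_q(4gR)}{R}.
\end{equation}
\end{lemma}
\begin{proof}
For $m \neq m'$, all zeros of $T_m - T_{m'}$ are roots of unity, so the $f_m$ for $m \in I$ are pairwise coprime. For each embedding $\iota$, the polynomial $\prod_{m \in I} \iota(B_m)$ is therefore separable. Let $Z_\iota$ be its set of roots. The cardinality $n$ of this set is independent of $\iota$ and satisfies
\begin{equation} \label{eq:size}
n \leq gR, \qquad [K_0:\QQ]\, n \leq 2gR.
\end{equation}
Taking the product over unordered pairs of distinct elements, put
\[
\Delta_\iota = \prod_{\{\pi,\pi'\} \subseteq Z_\iota} \frac{(\pi-\pi')^2}{\pi\pi'}.
\]
Since each $\pi$ divides $q$, the product of the $\Delta_\iota$ is a nonzero element of $\ZZ[1/p]$. Consequently,
\begin{equation} \label{eq:product formula}
\sum_\iota \bigl( \log_q |\Delta_\iota| - v(\Delta_\iota) \bigr) \geq 0.
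\end{equation}

We first estimate $|\Delta_\iota|$. Let $F$ be the normalization of $f$. If $\pi$ is a root of $f_m$ and $\alpha = \pi/\sqrt{q}$, then
\begin{equation} \label{eq:value}
F(\alpha) = -u q^{-1/2} T_m(\alpha).
\end{equation}
We may thus apply Lemma~\ref{lem:complex vandermonde} with $r = |u|q^{-1/2}$ to obtain
\begin{equation} \label{eq:complex bound}
\log_q |\Delta_\iota| \leq -\frac{n^2}{4g} + \frac{n^2}{2g} \log_q |u| + n + n \log_q(4n).
\end{equation}

We next estimate $v(\Delta_\iota)$. Unless otherwise indicated, sums over $\beta$ or $\beta'$ run over the $2g$ roots of $f$. Put
\[
\Lambda_\beta = \frac12 \sum_{\beta'} |\eps(\beta) - \eps(\beta')| = \frac12 \sum_{\beta'} \max\{|\eps(\beta)|, |\eps(\beta')|\},
\]
where the second equality comes from pairing $\beta'$ with $q/\beta'$. Since $\sum_\beta |\eps(\beta)| = 2D$, we have $\Lambda_\beta \geq \max\{D, g|\eps(\beta)|\}$. As $D \geq 1$, we deduce that
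\begin{equation} \label{eq:Lambda}
\Lambda_\beta - \frac12 \geq \frac{g}{2} |\eps(\beta)|, \qquad \text{while} \qquad \sum_\beta \Lambda_\beta \leq 4gD.
\end{equation}
In particular, the number $\rho_\beta = \Lambda_\beta - \frac12 - M|\eps(\beta)|$ is nonnegative.

For a root $\beta$ with class $\Gamma$, let $d_\Gamma$ be the number of roots of $f$ in $\Gamma$, and put
\[
\theta_{\iota,\beta} = \frac{\#(Z_\iota \cap \Gamma)}{R\, d_\Gamma}.
\]
By Lemma~\ref{lem:regular}(b), the classes of the roots of $f$ cover $Z_\iota$, and
\begin{equation} \label{eq:theta}
\sum_\beta \theta_{\iota,\beta} = \frac{n}{R}, \qquad \sum_\iota \theta_{\iota,\beta} \leq 1.
\end{equation}

Put $\kappa(x,y) = \frac12(v(x)+v(y)) - v(x-y)$, so that $-v(\Delta_\iota)$ is the sum of $\kappa(\pi,\pi')$ over ordered pairs of distinct elements of $Z_\iota$. If $x$ and $y$ lie in different classes, then $\kappa(x,y) = \frac12|\eps(x)-\eps(y)|$. To treat pairs within the class $\Gamma$ of $\beta$, take $\pi \in Z_\iota \cap \Gamma$. From $F(\alpha) = f(\pi)/(q^{g/2}\pi^g)$ and \eqref{eq:value}, we obtain
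\[
\Lambda_\beta + \sum_{\beta' \in \Gamma} \kappa(\pi,\beta') = \sum_{\beta'} \kappa(\pi,\beta') = -v(F(\alpha)) \leq \frac12 + M|\eps(\beta)|.
\]
That is, the polynomial $P(y) = \prod_{\beta' \in \Gamma} (y - \beta'/\beta)$, of degree $d_\Gamma$, satisfies $v(P(\pi/\beta)) \geq \rho_\beta$. By Lemma~\ref{lem:p-adic vandermonde} applied to the points $\pi/\beta$, the pairs within $\Gamma$ contribute at most $-d_\Gamma \rho_\beta (R^2\theta_{\iota,\beta}^2 - R\theta_{\iota,\beta})$. Adding up all pairs, we find that
\begin{equation} \label{eq:p-adic bound}
-v(\Delta_\iota) \leq \frac{R^2}{2} \sum_{\beta,\beta'} \theta_{\iota,\beta}\theta_{\iota,\beta'} |\eps(\beta)-\eps(\beta')| - R^2 \sum_\beta \rho_\beta \theta_{\iota,\beta}^2 + R \sum_\beta \Lambda_\beta \theta_{\iota,\beta}.
\end{equation}

Let $\overline{\theta} = n/(2gR)$ be the average of $\theta_{\iota,\beta}$ over $\beta$; by \eqref{eq:size}, $\overline{\theta} \leq 1/2$. The main terms of \eqref{eq:complex bound} and \eqref{eq:p-adic bound} add up to $R^2 Q_\iota$, where
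\[
Q_\iota = \frac12 \sum_{\beta,\beta'} \theta_{\iota,\beta}\theta_{\iota,\beta'} |\eps(\beta)-\eps(\beta')| - \sum_\beta \left( \Lambda_\beta - \frac12 \right) \theta_{\iota,\beta}^2 - g\overline{\theta}^2.
\]
Bounding the other terms using \eqref{eq:size}, \eqref{eq:Lambda}, and \eqref{eq:theta}, we see that \eqref{eq:product formula} implies
\begin{equation} \label{eq:combined}
-R^2 \sum_\iota Q_\iota \leq gR^2 \log_q|u| + 2DMR^2 + 4gDR + 2gR \bigl(1 + \log_q(4gR)\bigr).
\end{equation}

It remains to bound $Q_\iota$. Write $\theta_{\iota,\beta} = \overline{\theta} + \tau_{\iota,\beta}$, so that $\sum_\beta \tau_{\iota,\beta} = 0$. Upon expanding, all terms involving $\overline{\theta}$ cancel, leaving
\[
Q_\iota = \frac12 \sum_{\beta,\beta'} \tau_{\iota,\beta}\tau_{\iota,\beta'} |\eps(\beta)-\eps(\beta')| - \sum_\beta \left( \Lambda_\beta - \frac12 \right) \tau_{\iota,\beta}^2.
\]
The first term equals $-\int_{-\infty}^{\infty} \bigl( \sum_{\eps(\beta)<t} \tau_{\iota,\beta} \bigr)^2\, dt$, so it is nonpositive. By hypothesis, for each $\beta \in \Omega$ there is an $\iota$ with $\theta_{\iota,\beta} = 1$, and hence $\tau_{\iota,\beta} \geq 1/2$. By \eqref{eq:Lambda} and Lemma~\ref{lem:orbits}(a),
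\[
-\sum_\iota Q_\iota \geq \frac{g}{8} \sum_{\beta \in \Omega} \eps(\beta) \geq \frac{g}{16}.
\]
Substituting into \eqref{eq:combined} and dividing by $gR^2$ yields \eqref{eq:main inequality}.
\end{proof}

\section{Polygons of small depth}

We now combine Lemma~\ref{lem:inequality} with the pigeonhole principle. We retain the assumptions on $f$ and $u$ made in \eqref{eq:room} and just before it.

\begin{lemma} \label{lem:small depth}
Suppose that $g$ exceeds a suitable absolute constant, that $1 \leq D \leq g^{1/10}$, and that $|u| \leq q^{1/32}$. Fix a residue class modulo $8$ of parity opposite to that of $g$. Suppose that for all $m \in [1,\sqrt{g}]$ in this class:
\begin{enumerate}
\item[(a)] $f_m$ is noncyclotomic;
\item[(b)] the coefficient of $x^{g+m}$ in $f_m$ is nonzero; and
\item[(c)] either $p$ and $g$ are both odd, or $N(f_m)$ is not a square.
\end{enumerate}
Then $\xi$ is realized over $\FF_q$.
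\end{lemma}
\begin{proof}
Let $d(g) = g^{o(1)}$ be the number of divisors of $g$. Let $J$ be the set of $m \in [1,\sqrt{g}]$ in the given class which are coprime to the odd part of $g$. By inclusion--exclusion, for $g$ large we have
\[
\#J \geq \frac{\sqrt{g}}{8} \cdot \frac{\varphi(g)}{g} - d(g) \geq g^{2/5}.
\]
Put $M = \sqrt{g}$ and $R = \lceil g^{1/5} \rceil$. The right side of \eqref{eq:main inequality} is then at most $1/32 + o(1)$ as $g \to \infty$, uniformly in $q$ and $\xi$. For $g$ large, the hypotheses of Lemma~\ref{lem:inequality} therefore cannot hold for any $R$-element subset of $J$.

We first claim that $f_m$ is reducible for fewer than $2DR$ values of $m \in J$. For each such $m$, choose a monic irreducible factor $B_m$ of degree at most $g$. By Lemma~\ref{lem:orbits}(b) and Lemma~\ref{lem:regular}(b), $B_m$ has a root in the class of some root $\beta_m$ of $f$ with $\eps(\beta_m) > 0$. If the claim fails, then by Lemma~\ref{lem:orbits}(a) there are $R$ values of $m$ for which $\beta_m$ lies in the same orbit $\Omega$. For these $m$, the polynomial $B_m$ has a root in the class of each $\beta \in \Omega$. By Lemma~\ref{lem:regular}(c), it then vanishes at all roots of $f_m$ in that class. This contradicts Lemma~\ref{lem:inequality} with $K_0 = \QQ$.

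Now suppose that $f_m$ is irreducible and that its CM field contains a root of unity other than $\pm 1$. This field then contains $K_0 = \QQ(\zeta_n)$, where either $n=4$ or $n$ is an odd prime with $n-1$ dividing $2g$. There are at most $d(g)+1$ such values of $n$. By (c) and Lemma~\ref{lem:nonsquare}, the case $n=4$ does not arise when $p=2$. Hence $K_0$ is always at most tamely ramified at $p$.

We claim that each such $K_0$ arises for fewer than $R$ values of $m \in J$. Fix a root $\beta_0$ of $f$ with $\eps(\beta_0)>0$, and let $\Omega$ be its orbit. For each $m$ in question, choose a root $\pi_m$ of $f_m$ in the class of $\beta_0$, and let $B_m$ be its minimal polynomial over $K_0$. Since $K_0 \subseteq \QQ(\pi_m)$, this polynomial has norm $f_m$ and degree $2g/[K_0:\QQ] \leq g$. Given $\beta \in \Omega$, write $\beta = \sigma(\beta_0)$ with $\sigma \in \Gal(\Qpbar/\QQ_p)$, and let $\iota$ be the restriction of $\sigma$ to $K_0$. Then $\sigma(\pi_m)$ is a root of $\iota(B_m)$ in the class of $\beta$. As the wild inertia group fixes $K_0$, Lemma~\ref{lem:regular}(c) shows that every root of $f_m$ in this class is a root of $\iota(B_m)$. The claim now follows from Lemma~\ref{lem:inequality}.

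For $g$ large, we have $(2D + d(g) + 1)R < g^{2/5}$. Hence for some $m \in J$, the polynomial $f_m$ is irreducible and its CM field contains no roots of unity but $\pm 1$. Since $\gcd(g+m,2g) = 1$, condition (b) shows that $f_m \notin \ZZ[x^d]$ for all $d>1$. In view of (c), Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Polygons of large depth}

When the depth is large, congruences suffice. We use the following consequence of the Riemann hypothesis for function fields (see \cite{hsu} or \cite{cohen}). For $\ell$ prime and $1 \leq j < n$, the number of monic irreducible polynomials of degree $n$ over $\FF_\ell$ with prescribed values for the $j$ coefficients after the leading one is at least $(\ell^{n-j} - (j+1)\ell^{n/2})/n$. We need only the following special case.

\begin{lemma} \label{lem:prescribed}
There is an absolute constant $n_0 \geq 3$ such that for all primes $\ell$ and all $n \geq n_0$, the $\lfloor n/3 \rfloor$ coefficients after the leading one in a monic irreducible polynomial of degree $n$ over $\FF_\ell$ can be prescribed arbitrarily.
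\end{lemma}

\begin{lemma} \label{lem:large depth}
Suppose that $g$ exceeds a suitable absolute constant, that $D > g^{1/10}$, and that there exists a regular polynomial of weight at most $2/3$. Then $\xi$ is realized over $\FF_q$.
\end{lemma}
\begin{proof}
Choose distinct primes $\ell_1, \ell_2, \ell_3 \in \{3,13,17,19\}$ and $\ell_4,\ell_5 \in \{5,7,11\}$, all different from $p$, and let $L$ be their product. Perturb the given polynomial by adding $u_k p^{\lfloor a\xi(k) \rfloor + 1}$ to $c_k$ for $g/3 < k \leq g$, where $0 \leq u_k < L$. By \eqref{eq:concavity}, the weight increases by at most $gLq^{1-D/3}$, which is less than $1/3$ for $g$ large. The resulting polynomial $f = x^g h(x+q/x)$ is therefore admissible.

By choosing the $u_k$, we can prescribe $c_k$ modulo $L$ for all $k \in (g/3,g]$. Equivalently, we can prescribe the coefficients of $t^{g-k}$ in $h$ modulo $L$ for these $k$, as the two sets of coefficients are related by a unitriangular substitution. We arrange the following.
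\begin{itemize}
\item
Modulo $\ell_1$, the polynomial $h$ is irreducible; this is possible by Lemma~\ref{lem:prescribed}. Since the roots of $h$ are real and those of $f$ are not, $f$ is then irreducible over $\QQ$.
\item
Modulo $\ell_2$, the integer $N(f)$ is a quadratic nonresidue. This is possible because $(-1)^g N(f)$ reduces to the norm of the image of $h$ in the \'etale algebra $\FF_{\ell_2}[t]/(t^2-4q)$, and every element of $\FF_{\ell_2}^\times$ is a norm.
\item
Modulo $\ell_3$, both $c_{g-1}$ and $c_g$ are nonzero. Then $f \notin \ZZ[x^d]$ for all $d>1$.
\item
Modulo each $\ell \in \{\ell_4,\ell_5\}$, the polynomial $h$ has a simple root $x_0 + q/x_0$ for some $x_0 \in \FF_\ell^\times$ with $x_0^2 \neq q$. Then $x_0$ is a simple root of $f$ modulo $\ell$, so $K$ embeds into $\QQ_\ell$. The number of roots of unity in $K$ thus divides $\gcd(\ell_4-1,\ell_5-1) = 2$.
\end{itemize}
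The result now follows from Lemma~\ref{lem:criterion}.
\end{proof}

From now on, fix an absolute constant $g_0$ such that Lemma~\ref{lem:small depth} and Lemma~\ref{lem:large depth} apply for all $g \geq g_0$.

\section{Sparse polynomials: large field case}

In this section, we prove Theorem~\ref{thm:large}. We start with a supply of regular polynomials for $a=1$, which will be used again in the next section. Let $S \subseteq \{1,\dots,g-s\}$ consist of the abscissas of the following points, for each edge of $\xi$ of slope less than $1/2$:
\begin{itemize}
\item the right endpoint of the edge; and
\item the last lattice point of the edge before that endpoint, if the number of segments into which the lattice points cut the edge is divisible by $p$.
\end{itemize}

\begin{lemma} \label{lem:prime base}
Suppose that $q=p$. Let $f$ be the $q$-symmetric polynomial with $c_k = u_k p^{\xi(k)}$ for $k \in S$ and $c_k = 0$ for the other $k \in [1,g]$, where the $u_k$ are integers prime to $p$. Then $f$ is regular and $w(f) < \max_k |u_k|/(\sqrt{p}-1)$.
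\end{lemma}
\begin{proof}
Each residual polynomial of slope less than $1/2$ involves exactly the monomials $Y^n, 1$ with $p \nmid n$, or exactly the monomials $Y^n, Y, 1$ with $p \mid n$. In both cases it is separable. The weight is $\sum_{k \in S} |u_k| p^{-\delta(k)}$, and the numbers $2\delta(k)$ for $k \in S$ are distinct positive integers.
\end{proof}

Given a positive integer $L$, we say that $q$ is \emph{large for $L$} if $p \nmid L$ and either $a=1$ and $p \geq C(L)$, or $a \geq C(L)$. Here $C(L)$ is a sufficiently large constant depending only on $L$; we take it large enough to ensure that $q \geq 5^{32}$. We call an index $k \in [1,g]$ \emph{free} if $\xi(k) \leq \lfloor (k-1)/2 \rfloor$. This holds if $\delta(k) \geq 1$, or if $k$ is odd and $\delta(k) \geq 1/2$.

\begin{lemma} \label{lem:large base}
Suppose that $q$ is large for $L$.
\begin{enumerate}
\item[(a)] There is a regular polynomial of weight at most $1/8$ for which $c_1,\dots,c_g$ are divisible by $L$.
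\item[(b)] Given at most two free indices, there is an admissible polynomial of weight at most $3/8$ for which $c_k$ has any prescribed residue modulo $L$ at these indices, and is divisible by $L$ for the other $k \in [1,g]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a=1$, part (a) follows from Lemma~\ref{lem:prime base} with all $u_k$ equal to $L$. Suppose instead that $a$ is large. Working from left to right, choose for each edge of slope less than $1/2$ an irreducible polynomial over $\FF_p$ of the required degree with nonzero constant term. Scale it so that its leading coefficient is the constant term of the previous polynomial (or $1$ for the first edge). If the first polynomial has degree $n \geq n_0$, use Lemma~\ref{lem:prescribed} to make the $\lfloor n/3 \rfloor$ coefficients after the leading one vanish. If $a$ is even and $s>0$, choose for the edge of slope $1/2$ the appropriate scalar multiple of $Y^{2s} + cY^s + 1$, where $Y^2+cY+1$ is irreducible over $\FF_p$. Every root of this polynomial has even degree over $\FF_p$.

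Lift each nonzero coefficient so chosen, at an index $k \in [1,g]$, to a multiple of $L$ in $[1,pL]$, and multiply by $q^{\xi(k)}$ to obtain $c_k$. Set the other $c_k$ equal to zero. The resulting polynomial $f$ is regular. For the indices $k \in [1,g-s]$ with $c_k \neq 0$, the numbers $2a\delta(k)$ are distinct integers. They are all at least $a/n_0$, because $2a\delta \geq a$ at the end of the first edge and the first such index lies at least a fraction $1/n_0$ of the way along this edge. Hence
\[
w(f) \leq pL \Biggl( p^{-a/2} + \sum_{j \geq a/n_0} p^{-j/2} \Biggr) \leq 5L\, p^{1 - a/(2n_0)},
\]
which is at most $1/8$ once $a$ is large in terms of $L$. This proves (a).

For (b), start with the polynomial from (a) and let $k$ be one of the given indices. If $a$ is large, add $jp\,q^{\lfloor (k-1)/2 \rfloor}$ to $c_k$ for the appropriate $j \in [0,L)$; this is a perturbation. If $a=1$, add $jp^{\lfloor (k-1)/2 \rfloor}$ with $j \in [0,2L)$. Two values of $j$ give the required residue, and at least one of them preserves the Newton polygon; condition \eqref{eq:honda-tate} is automatic. In either case the weight increases by at most $1/8$.
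\end{proof}

We next rule out roots of unity and make $N(f)$ a nonsquare, using a single congruence. For the rest of this section, let $\ell \in \{7,11\}$ be different from $p$. Fix $u \in \{1,\dots,5\}$ such that $q^{g-1}(q-u^2)$ is a quadratic nonresidue modulo $\ell$. To see that $u$ exists, recall that the Legendre symbols of the values of a separable quadratic polynomial over $\FF_\ell$ sum to $\pm 1$. At least $(\ell-3)/2 \geq 2$ arguments therefore give nonresidues, and we take a nonzero one, changing its sign if needed.

\begin{lemma} \label{lem:mod ell}
Let $f$ be a $q$-symmetric polynomial with $w(f) < 1/2$. Suppose that
\begin{equation} \label{eq:mod ell}
f \equiv x^{2g} + q^g + u\phi_m \pmod{\ell}
\end{equation}
for some $m \in [0,g)$ with $g+m$ odd. Then $f$ is noncyclotomic and $N(f)$ is not a square.
\end{lemma}
\begin{proof}
We have $N(f) \equiv 4q^{g-1}(q-u^2) \pmod{\ell}$, which proves the second assertion. Suppose that $F(\zeta) = 0$ for a root of unity $\zeta$. For every conjugate $\zeta'$ of $\zeta$, one of $\pm \zeta'$ is also a zero of $F$. By \eqref{eq:close to Tg}, all conjugates of the algebraic integer $T_g(\zeta)$ have absolute value less than $1$, so $T_g(\zeta) = 0$. Now \eqref{eq:mod ell} shows that $T_m(\zeta)/\ell$ is an algebraic integer. Its conjugates have absolute value at most $2/\ell$, so $T_m(\zeta) = 0$ as well. Thus $\zeta^{2g} = \zeta^{2m} = -1$, and $(-1)^m = \zeta^{2gm} = (-1)^g$, a contradiction.
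\end{proof}

\begin{lemma} \label{lem:large field main}
Suppose that $q$ is large for $\ell$, and that $D = 1/2$ or $g \geq g_0$. Then $\xi$ is realized over $\FF_q$.
\end{lemma}
\begin{proof}
If $D=1/2$, then the index $g-s$ is odd and free. By Lemma~\ref{lem:large base}(b), there is an admissible polynomial of weight at most $3/8$ satisfying \eqref{eq:mod ell} with $m=s$. It is irreducible by Lemma~\ref{lem:mod ell} and Lemma~\ref{lem:orbits}(b), and Lemma~\ref{lem:criterion} applies.

Otherwise, take $f$ as in Lemma~\ref{lem:large base}(a) with $L = \ell$. If $D > g^{1/10}$, apply Lemma~\ref{lem:large depth}. If $1 \leq D \leq g^{1/10}$, then each $f_m = f + u\phi_m$ has weight less than $1/2$ and satisfies \eqref{eq:mod ell}. In particular, its coefficient of $x^{g+m}$ is nonzero. By Lemma~\ref{lem:mod ell}, the remaining hypotheses of Lemma~\ref{lem:small depth} also hold.
\end{proof}

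This leaves finitely many dimensions, in each of which we may let the auxiliary primes depend on $g$.

\begin{lemma} \label{lem:bounded dimension}
Suppose that $D \geq 1$, so that $g \geq 2$. Let $\ell_1, \ell_2 > 11$ be primes with $\ell_1 \equiv 1 \pmod{4g}$ and $\ell_2 \equiv -1 \pmod{(2g+1)!}$. If $q$ is large for $\ell\ell_1\ell_2$, then $\xi$ is realized over $\FF_q$.
\end{lemma}
\begin{proof}
Choose $m \in \{1,2\}$ with $g+m$ odd. The index $g$ is free. So is the odd index $g-m$: for $g \neq 3$ this follows from \eqref{eq:concavity}, while for $g=3$ the condition $D \geq 1$ forces the first slope of $\xi$ to be $0$.

Choose a primitive root $\gamma_1 \in \FF_{\ell_1}$ with $\gamma_1^2 \neq q^g$; this is possible because there are more than two primitive roots. Since $\ell_2 - 1 > 2g$, we can also choose $x_0 \in \FF_{\ell_2}^\times$ with $x_0^{2g} \neq q^g$; put $\gamma_2 = x_0^g$. By Lemma~\ref{lem:large base}(b), there is an admissible polynomial $f$ of weight at most $3/8$ satisfying \eqref{eq:mod ell} and
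\[
f \equiv (x^g - \gamma_j)(x^g - q^g/\gamma_j) \pmod{\ell_j} \qquad (j=1,2).
\]

By Kummer theory, $x^g - \gamma_1$ is irreducible over $\FF_{\ell_1}$, so it divides the reduction of some irreducible factor of $f$ over $\QQ$. The roots of this factor are stable under $x \mapsto q/x$, so its reduction is also divisible by the coprime polynomial $x^g - q^g/\gamma_1$. Hence $f$ is irreducible.

Since $x_0$ is a simple root of $f$ modulo $\ell_2$, the number of roots of unity in $K$ divides $\ell_2-1$. It is therefore not divisible by $4$ or by any odd prime up to $2g+1$; as $[K:\QQ] = 2g$, it equals $2$. Finally, the coefficient of $x^{g+m}$ is nonzero and $\gcd(g+m,2g)=1$, so $f \notin \ZZ[x^d]$ for all $d>1$. We conclude using Lemma~\ref{lem:mod ell} and Lemma~\ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
For each $g$ with $2 \leq g < g_0$, fix two candidates for each of the primes $\ell_1,\ell_2$ in Lemma~\ref{lem:bounded dimension}, so that $p$ can always be avoided. Only finitely many moduli $L$ then appear in Lemma~\ref{lem:large field main} and Lemma~\ref{lem:bounded dimension}. Let $C$ be the largest of the corresponding constants $C(L)$. Every $\xi$ is realized over $\FF_{p^a}$ if $a \geq C$, or if $a=1$ and $p \geq C$. By base extension, the same holds for all $a$ when $p \geq C$. This covers all $q \geq C^C$.
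\end{proof}

\section{Sparse polynomials: prime field case}

In this section, we prove Theorem~\ref{thm:prime}. Assume that $q = p \geq 7$, and let $f$ be the polynomial of Lemma~\ref{lem:prime base} with signs $u_k = \pm 1$. Then
\begin{equation} \label{eq:seven}
w(f) < \frac{1}{\sqrt{7}-1} < 0.608, \qquad w(f) + p^{-1/2} < 0.608 + 0.378 < 1,
\end{equation}
so \eqref{eq:room} holds with $u=1$. There is no longer room to impose \eqref{eq:mod ell}. We replace it with a $p$-adic argument and a choice of signs.

\begin{lemma} \label{lem:levels}
Let $C_0, C_1, \dots, C_n$ be Laurent polynomials, each of the form $0$, $\pm 1$, $\pm T_r$, or $T_r + T_m$. If $\sum_j p^{-j/2} C_j$ vanishes at a root of unity $\zeta$, then each $C_j$ vanishes at $\zeta$.
\end{lemma}
\begin{proof}
We have $T_r = z^{-r}(1+z^{2r})$ and
\begin{equation} \label{eq:sum to product}
T_r + T_m = z^{-r}(1+z^{r+m})(1+z^{r-m}).
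\end{equation}
For a root of unity $\omega \neq -1$, we have $0 \leq v(1+\omega) \leq 1/(p-1)$. Each nonzero $C_j(\zeta)$ therefore has valuation in $[0,1/3]$. The nonzero terms of the sum thus have distinct valuations and cannot cancel.
\end{proof}

\begin{lemma} \label{lem:signs}
Suppose that $D \geq 1$ and that $g$ is even. The signs $u_k$ can be chosen so that $u_k = 1$ if $\delta(k) = 1/2$, and $N(f+\phi_m)$ is not a square for any odd $m \in [1,g)$.
\end{lemma}
\begin{proof}
Put $\mu_k = 2$ for $k<g$ and $\mu_g = 1$. Independently of $m$, we have $N(f+\phi_m) = p^g(X^2 - pY^2)$, where
\[
X = 2 + \sum_{k \in S \text{ even}} \mu_k u_k p^{-\delta(k)}, \qquad Y = \frac{2}{p} + \sum_{k \in S \text{ odd}} 2u_k p^{-\delta(k)-1/2}.
\]
If $2D$ is odd, then $D \geq 3/2$. For any choice of signs we then have $v(pY^2) = -2D < v(X^2)$, so $N(f+\phi_m)$ has the odd valuation $g-2D$.

Suppose that $2D$ is even, so that $S$ contains the even index $g-s$. All terms in $X$ and $Y$ lie in $\ZZ[1/p]$ and are nonzero modulo $3$. If $y$ and $y'$ are nonzero elements of $\FF_3$, then exactly one of $y \pm y'$ is zero. Choosing signs successively in order of increasing $k$, we can therefore ensure that $Y \not\equiv 0 \pmod{3}$. If there is an index with $\delta(k) = 1/2$, it comes first and receives the sign $+1$, as $4/p \not\equiv 0 \pmod 3$. In the same way we can make $X$ zero or nonzero modulo $3$, as we wish. We make it zero if $p \equiv 1 \pmod{3}$ and nonzero if $p \equiv 2 \pmod{3}$. In both cases $N(f+\phi_m) \equiv -1 \pmod{3}$.
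\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $g \geq g_0$. If $D > g^{1/10}$, we may apply Lemma~\ref{lem:large depth} by \eqref{eq:seven}. For the other cases, recall from the proof of Lemma~\ref{lem:mod ell} that $T_g$ and $T_m$ have no common zero when $g+m$ is odd.

If $D = 1/2$, then $S = \{g-s\}$ and $g-s$ is odd. Taking $u_{g-s} = 1$, we have $F = T_g + p^{-1/2}T_s$ if $s>0$ and $F = T_g + p^{-1/2}$ if $s=0$. By Lemma~\ref{lem:levels}, $f$ is noncyclotomic, and so is irreducible by Lemma~\ref{lem:orbits}(b). If $g$ is even, then $s>0$ and $N(f) = 4p^{g-1}(p-1)$ is not a square. Hence Lemma~\ref{lem:criterion} applies.

It remains to treat $1 \leq D \leq g^{1/10}$, for which we verify the hypotheses of Lemma~\ref{lem:small depth} with $u=1$. Choose the signs as in Lemma~\ref{lem:signs} if $g$ is even, and all equal to $+1$ if $g$ is odd; then (c) holds. Condition (b) holds because $c_{g-m}$ is either zero or of valuation $\xi(g-m) < (g-m-1)/2$.

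To check (a), write the normalization of $f_m$ as $\sum_j p^{-j/2} C_j$, placing the term indexed by $k \in S$ in $C_{2\delta(k)}$ and the term $T_m$ in $C_1$. This has the form considered in Lemma~\ref{lem:levels}, with $C_0 = T_g$. It thus suffices to ensure that $T_g$ and $C_1$ have no common zero. If no $k \in S$ has $\delta(k) = 1/2$, then $C_1 = T_m$ and any residue class of the correct parity will do.

Otherwise $C_1 = T_r + T_m$, where $r = g-k$ has the same parity as $m$. Let $v_2$ denote the $2$-adic valuation and put $\nu = v_2(g)$. The order of any zero of $T_g$ has $2$-adic valuation $\nu+2$. By \eqref{eq:sum to product}, a common zero would force $v_2(r+m)$ or $v_2(r-m)$ to equal $\nu+1$. We exclude this by choosing the class of $m$ modulo $8$ as follows.
\begin{itemize}
\item If $\nu = 0$, then $r$ is even. Take $m \equiv r$, so that both valuations are at least $2$.
\item If $\nu = 1$, then $r$ is odd. Take $m \equiv r$, so that $v_2(r+m) = 1$ and $v_2(r-m) \geq 3$.
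\item If $\nu \geq 2$, then $r$ is odd. Take $m \equiv r+4$, so that $v_2(r+m) = 1$ and $v_2(r-m) = 2$.
\end{itemize}
Thus (a) holds, and Lemma~\ref{lem:small depth} shows that $\xi$ is realized over $\FF_p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bilu}
Y. Bilu, Limit distribution of small points on algebraic tori, \textit{Duke Math. J.} \textbf{89} (1997), 465--476.

\bibitem{bombieri}
E. Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \textit{Amer. J. Math.} \textbf{105} (1983), 295--308.

\bibitem{vanbommel-etc}
R. van Bommel, E. Costa, W. Li, B. Poonen, and A. Smith, Abelian varieties of prescribed order over finite fields, arXiv:2106.13651.

\bibitem{chai-oort}
C.-L. Chai and F. Oort, Monodromy and irreducibility of leaves, \textit{Ann. of Math.} \textbf{173} (2011), 1359--1396.

\bibitem{chavdarov}
N. Chavdarov, The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy, \textit{Duke Math. J.} \textbf{87} (1997), 151--180.

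\bibitem{cohen}
S.\,D. Cohen, Explicit theorems on generator polynomials, \textit{Finite Fields Appl.} \textbf{11} (2005), 337--357.

\bibitem{dipippo-howe}
S.\,A. DiPippo and E.\,W. Howe, Real polynomials with all roots on the unit circle and abelian varieties over finite fields, \textit{J. Number Theory} \textbf{73} (1998), 426--450.

\bibitem{favre-rivera}
C. Favre and J. Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \textit{Math. Ann.} \textbf{335} (2006), 311--361.

\bibitem{fekete}
M. Fekete, \"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten, \textit{Math. Z.} \textbf{17} (1923), 228--249.

\bibitem{howe}
E.\,W. Howe, Kernels of polarizations of abelian varieties over finite fields, \textit{J. Algebraic Geom.} \textbf{5} (1996), 583--608.

\bibitem{howe-zhu}
E.\,W. Howe and H.\,J. Zhu, On the existence of absolutely simple abelian varieties of a given dimension over an arbitrary field, \textit{J. Number Theory} \textbf{92} (2002), 139--163; arXiv:math/0002205.

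\bibitem{hsu}
C.-N. Hsu, The distribution of irreducible polynomials in $\FF_q[t]$, \textit{J. Number Theory} \textbf{61} (1996), 85--96.

\bibitem{kedlaya}
K.\,S. Kedlaya, Abelian varieties over $\FF_2$ of prescribed order, arXiv preprint (2021).

\bibitem{lenstra-oort}
H.\,W. Lenstra, Jr. and F. Oort, Simple abelian varieties having a prescribed formal isogeny type, \textit{J. Pure Appl. Algebra} \textbf{4} (1974), 47--53.

\bibitem{manin}
Yu.\,I. Manin, The theory of commutative formal groups over fields of finite characteristic, \textit{Russian Math. Surveys} \textbf{18} (1963), no.~6, 1--83.

\bibitem{tate}
J. Tate, Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T. Honda), \textit{S\'eminaire Bourbaki} 1968/69, expos\'e 352, Lecture Notes in Math. 179, Springer, 1971, 95--110.

\end{thebibliography}

\end{document}
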